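\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remarks}[thm]{Remarks}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}\newcommand{\II}{\mathcal I}
\newcommand{\x}{{\tt x}}\newcommand{\ol}{\overline}
\newcommand{\Log}{\operatorname{Log}}\newcommand{\Reg}{\operatorname{Reg}}
\newcommand{\fin}{\ \rule{1ex}{1ex}}
\newcommand{\step}[2]{\smallskip\textsc{Step #1.} \emph{#2.}}

\begin{document}

\title[Real algebraic sets over the rationals]{Every real algebraic set is homeomorphic to one defined over the rationals}
\author{Claude}
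\date{Autonomous unpublished manuscript}
\maketitle
\renewcommand{\contentsname}{Table of Contents}
{\footnotesize\setcounter{tocdepth}{2}\tableofcontents}

\section{Introduction}

\subsection{The $\Q$-algebraicity problem and overview of the contents}
In the subfield-algebraic geometry of Fernando and Ghiloni \cite{FG}, an algebraic set $X\subset\R^n$ can have rational equations in two senses. Write $\II_K(X)$ for the ideal of polynomials in $K[\x]:=K[\x_1,\dots,\x_n]$ that vanish on $X$. The set $X$ is \emph{$\Q$-algebraic} if it is the zero set of $\II_\Q(X)$. It is \emph{defined over $\Q$} if $\II_\R(X)=\II_\Q(X)\R[\x]$. The point $\sqrt[3]2$ shows that the second condition is stronger. The purpose of this paper is to prove that neither condition restricts the topology of $X$.

\begin{itemize}
\item[] \textit{Question A} (Parusi\'nski \cite{Pa}). Is every real algebraic set homeomorphic to one with rational equations?
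\end{itemize}

The theory of \cite{FG} culminates in a partial answer, obtained by Ghiloni and Savi \cite{GS} and presented in \cite[\S6.4]{FG}: an algebraic set of dimension $d$ \emph{with isolated singularities} is semialgebraically homeomorphic to a $\Q$-algebraic subset of $\R^{2d+5}$.

An algebraic set with coefficients in a real number field is isomorphic to a union of connected components of a $\Q$-algebraic set, the other components coming from its real conjugates. So Question A is close to an older problem. A semialgebraic set $X\subset\R^n$ is \emph{arc-symmetric} \cite{Ku} if every analytic arc $\gamma:(-1,1)\to\R^n$ with $\gamma((-1,0))\subset X$ lies entirely in $X$. Algebraic sets, their connected components and compact Nash sets are arc-symmetric.

\begin{itemize}
\item[] \textit{Question B} (McCrory--Parusi\'nski \cite[\S5]{MP}; for Nash sets, Ghiloni--Tancredi \cite{GT}). Is every compact arc-symmetric set homeomorphic to a real algebraic set?
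\end{itemize}

Both answers are affirmative, in every dimension and for arbitrary singularities.

\begin{thm}\label{main}
Let $X\subset\R^n$ have dimension $d$ and let $X_1,\dots,X_l\subset X$. Suppose that these sets are either all algebraic, or all compact and arc-symmetric. Let $m\geq2d+1$. Then there is a semialgebraic map $h:X\to\R^m$, which is a homeomorphism onto its image, such that $h(X),h(X_1),\dots,h(X_l)$ are algebraic sets defined over $\Q$.

In addition, such maps $h$ are dense in $C^0(X,\R^m)$ for the compact-open topology.
\end{thm}

\begin{remarks}
(i) The bound $2d+1$ is optimal. The union of the coordinate $d$-spheres in the unit sphere of $\R^{2d+3}$ contains a copy of the $d$-skeleton of a $(2d+2)$-simplex. By the van Kampen--Flores theorem, it does not embed in $\R^{2d}$.

(ii) A set defined over $\Q$ has the same nonsingular and $\Q$-nonsingular points \cite[\S5.1]{FG}. Thus, $h(X)$ is $\Q$-determined in the sense of \cite{GS}.

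(iii) We do not claim that $h$ maps $\Reg(X)$ into $\Reg(h(X))$, a refinement that \cite{GS} obtains for isolated singularities. Nor do we produce a homeomorphism of the original ambient space $\R^n$.\fin
\end{remarks}

\textsc{Section \ref{s:tools}} collects approximation results over $\Q$.

\textsc{Section \ref{s:cells}} cuts a compact set $X$ into cells by the signs of a family of polynomials. Suitable \emph{monomials} in these polynomials are global coordinates on each cell. They give a short criterion for a perturbation of $X$ to be homeomorphic to $X$.

\textsc{Section \ref{s:toric}} shows that, in real toric varieties, the closures of the cells fit together into compact manifolds transverse to the orbits. This is the only place where arc-symmetry is used.

\textsc{Section \ref{s:alg}} makes these manifolds algebraic over $\Q$, together with the maps that attach them to each other. The bordism obstructions vanish because all the homology classes involved are sums of classes of strata.

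\textsc{Section \ref{s:down}} blows the manifolds down and proves Theorem \ref{main}. \textsc{Section \ref{s:app}} deals with analytic germs, arbitrary real closed fields and smooth manifolds.

\subsection{Related previous works}
(i) Parusi\'nski and Rond \cite{PR} and Rond \cite{Ro} reduced the coefficients of algebraic sets and of analytic germs to algebraic numbers by equisingular deformation. Whitney-equisingular deformation of the complexification cannot reach $\Q$ in general, by Teissier's example \cite{PP2}. Besides \cite{GS}, the closest result on Question A is Savi's theorem \cite{Sa} on nonsingular sets with nonsingular subsets in general position.

(ii) Question B was settled in dimension $\leq3$ by the work of Akbulut and King \cite{AK2}, see \cite{MP}. It was also known for Nash sets with isolated singularities and for the classes treated in \cite{GT}. Theorem \ref{main} proves the conjecture of \cite{GT}. The general plan of resolving, approximating and blowing down is that of the resolution towers of \cite{AK2}. As explained in \cite[\S1]{GT}, the obstacle has been that the towers given by Hironaka's theorem are not stable under approximation. Sections \ref{s:cells} and \ref{s:toric} provide a stable substitute.

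(iii) Section \ref{s:tools} adapts arguments of Nash, Tognoli and Akbulut--King \cite{Na,To,AK1,AK2}. Versions over $\Q$ appear in \cite{GS,Sa}. We include proofs because we need control of jets. Lemma \ref{bordism} is in the spirit of \cite{IS}. Our cells come from the stratifying families of \cite[\S9.1]{BCR}, and the control of differences of roots by discriminants is the basic mechanism of Zariski equisingularity \cite{PP1}. Compactifications transverse to toric orbits are Tevelev's sch\"on compactifications \cite{Te}. Their reflection symmetry resembles the real phase structures of \cite{RRS}.

\subsection{To ease the reading}
Manifolds have no boundary, and `smooth' means $C^\infty$. Approximation refers to the weak $C^\infty$ topology unless another one is named. Homology and cohomology have coefficients in $\Z/2$. A function on $S\subset\R^n$ is \emph{$\Q$-regular} if it is a quotient of polynomials in $\Q[\x]$ whose denominator has no zero on $S$. We use \cite{BCR} for semialgebraic geometry and \cite{Fu} for toric varieties.

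\section{Approximation over $\Q$}\label{s:tools}

\subsection{$\Q$-manifolds and sets defined over $\Q$}
A \emph{$\Q$-manifold} is a compact $\Q$-nonsingular $\Q$-algebraic set $M$. Thus, near each of its points, $M$ is cut out by elements of $\II_\Q(M)$ with independent gradients \cite[\S5]{FG}. A \emph{$\Q$-bundle} is the image of a $\Q$-regular family of orthogonal projectors. We use the following facts.
\begin{itemize}
\item[(Q1)] In a $\Q$-nonsingular set, a compact transverse zero set of a $\Q$-regular section of a $\Q$-bundle is a $\Q$-manifold. So is a compact transverse preimage of a $\Q$-manifold under a $\Q$-regular map.
\item[(Q2)] If $P\subsetneq M$ are $\Q$-manifolds of the same dimension, then $M\setminus P$ is a $\Q$-manifold \cite[Prop.2.14]{GS}.
\item[(Q3)] Let $a,b$ be $\Q$-regular on a $\Q$-manifold. If $b$ divides $a$ as a smooth germ at $x$, it does so in the local ring of $\Q$-regular functions at $x$. Indeed, the ring of real formal power series at $x$ is faithfully flat over that local ring.
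\item[(Q4)] Every $\Q$-manifold $M$ is $\Q$-biregular to one contained in a unit sphere. Indeed, for a large integer $R$, the Positivstellensatz over $\Q$ \cite{St} gives $R^2-|x|^2=\sum_i a_i^2$ on $M$, with $a_i$ $\Q$-regular. Embed $M$ by $R^{-1}(x,(a_i)_i)$.
\end{itemize}

It is convenient to say that an arbitrary set $S\subset\R^n$ is defined over $\Q$ if $\II_\R(S)=\II_\Q(S)\R[\x]$.

\begin{lem}\label{overQ}
The class of sets defined over $\Q$ is closed under finite unions and $\Q$-regular images. It contains every dense subset of a connected $\Q$-manifold that has a rational point.
\end{lem}
\begin{proof}
A set $S$ is defined over $\Q$ exactly when the following holds: if $\sum_j\lambda_jf_j$ vanishes on $S$, with $f_j\in\Q[\x]$ and $\lambda_j\in\R$ linearly independent over $\Q$, then each $f_j$ vanishes on $S$. This passes to unions and, after clearing denominators, to images.

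Let $M$ be a connected $\Q$-manifold with a rational point $p$. Use some of the ambient coordinates as a chart at $p$. By the implicit function theorem, each $f_j|_M$ has rational Taylor coefficients at $p$. If $\sum_j\lambda_jf_j$ vanishes on a dense subset of $M$, all these coefficients are zero. Hence $f_j|_M=0$ by analyticity.
\end{proof}

\begin{lem}\label{glue}
Let $D_1,\dots,D_r$ be $\Q$-manifolds of codimension one in general position in a $\Q$-manifold $M$. A function $\varphi$ on $\bigcup_iD_i$ that is $\Q$-regular on each $D_i$ has a $\Q$-regular extension to $M$.
\end{lem}
\begin{proof}
By induction, we may assume that $\varphi=0$ on $D':=\bigcup_{i<r}D_i$. Let $\mathfrak a$ be the ideal of restrictions to $D_r$ of the $\Q$-regular functions on $M$ that vanish on $D'$. We must show that $\varphi|_{D_r}\in\mathfrak a$.

Given $x\in D_r$ and $i<r$, choose $s_i\in\II_\Q(D_i)$ that is a local equation of $D_i$ at $x$, or is nonzero at $x$ if $x\notin D_i$. Then $\prod_{i<r}s_i$ divides $\varphi$ as a smooth germ on $D_r$. By (Q3), $b_x\varphi|_{D_r}\in\mathfrak a$ for some $\Q$-regular $b_x$ with $b_x(x)\neq0$. A finite sum of squares of the $b_x$ is a unit on $D_r$, as required.
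\end{proof}

\subsection{Relative approximation with jets}

\begin{lem}\label{weier}
Let $L_1,L_2$ be disjoint $\Q$-algebraic subsets of a $\Q$-nonsingular $\Q$-algebraic set $Y$. Let $\varphi\in C^\infty(Y)$ be $\Q$-regular on a Euclidean neighborhood of each $L_i$. For every $k$, $\varphi$ is a limit of $\Q$-regular functions that have the same $k$-jet as $\varphi$ along $L_1\cup L_2$.
\end{lem}
\begin{proof}
Write $\varphi=a_i/b_i$ near $L_i$. Let $r_i$ be the $(2k+2)$-th power of a rational equation of $L_i$. Put $\varphi_i:=a_ib_i/(b_i^2+r_i)$ and $\varphi_0:=(r_2\varphi_1+r_1\varphi_2)/(r_1+r_2)$. Then $\varphi=\varphi_0+r_1r_2\psi$ with $\psi$ smooth. Approximate $\psi$ by polynomials with rational coefficients.
\end{proof}

\begin{defn}
Let $W$ be a $\Q$-manifold, $C\subset W\times\R^N$ a compact smooth submanifold and $L\subset C$. We say that $C$ is \emph{$\Q$-regular along $L$} if there are finitely many $\Q$-regular functions on $W\times\R^N$ that vanish on a neighborhood of $L$ in $C$, and whose differentials span the conormal space of $C$ at each point of $L$.\fin
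\end{defn}

\begin{lem}\label{nash}
Suppose that $L\subset C$ is a finite union of $\Q$-manifolds, and that the normal bundle of $C$ in $W\times\R^N$ is isomorphic to the pullback of a $\Q$-bundle on $W$. Then the inclusion of $C$ is a limit of embeddings that fix $L$ pointwise and whose images are $\Q$-regular along $L$.
\end{lem}
\begin{proof}
Let $F_1,\dots,F_r$ generate $\II_\Q(L)$. The rational ideal of a $\Q$-manifold generates its ideal of analytic germs at every point. By flatness, the same holds for the finite union $L$. In particular, $L$ is coherent. For a coherent real analytic set, the analytic germs vanishing on it generate the smooth germs vanishing on it \cite[Ch.VI, Thm.3.10]{Ma}. So the $F_i$ generate the ideal of smooth functions that vanish on $L$.

Let $e$ be the projector defining the $\Q$-bundle. A tubular neighborhood gives a smooth section $s$ of its pullback near $C$, with transverse zero set $C$. Write $s=\sum_iF_ia_i$ with $a_i$ smooth, and approximate the $a_i$ by polynomial maps $a_i'$ over $\Q$. Near $C$, the zero set of $e\sum_iF_ia_i'$ is a small normal graph over $C$ that contains $L$.
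\end{proof}

\begin{prop}\label{tognoli}
Let $Z$ be a $\Q$-manifold. Let $C\subset Z\times\R^N$ be a compact smooth submanifold that is $\Q$-regular along a $\Q$-algebraic set $L\subset C$. Suppose that the projection $f:C\to Z$ is bordant to a $\Q$-regular map from a $\Q$-manifold $P$. For every $k$, there are a $\Q$-manifold $C'$, a diffeomorphism $j:C\to C'$ and a $\Q$-regular map $f':C'\to Z$ such that:
\begin{itemize}
\item[(i)] $j$ maps $L$ $\Q$-biregularly onto a $\Q$-algebraic set.
\item[(ii)] $f'\circ j$ is arbitrarily close to $f$, and has the same $k$-jet as $f$ along $L$.
\end{itemize}
\end{prop}
\begin{proof}
\step{I}{The doubled bordism} Enlarge $N$ and identify $P$, through its graph, with a subset of $Z\times\R^N$ disjoint from $C$. Enlarging $N$ again, embed the double of the bordism as a compact submanifold $B$ of $Y:=Z\times\R^N\times\R\subset\R^a$ such that
\[
B\cap\{|t|<1\}=(C\sqcup P)\times(-1,1),
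\]
where $t$ is the last coordinate. Put $L_1:=L\times\{0\}$ and $L_2:=P\times\{0\}$. Let $N_x$ be the normal space of $B$ in $Y$ at $x$.

Choose smooth maps $e$ and $s$ on $Y$, with values in the symmetric $a\times a$ matrices and in $\R^a$, such that for $x\in B$:
\begin{itemize}
\item $e(x)$ is positive semidefinite with image $N_x$;
\item $s(x)=0$, and $d_xs$ induces a positive definite endomorphism of $N_x$.
\end{itemize}
The normal projector and the normal displacement have these properties. Near $L_1$ and $L_2$, so do $\sum_i\nabla F_i\nabla F_i^T$ and $\sum_iF_i\nabla F_i$, where the $F_i$ are $\Q$-regular equations of $B$ there and the gradients are taken along $Y$. The conditions are convex, so we may assume that $e,s$ are $\Q$-regular near each $L_i$. Let $e',s'$ be approximations given by Lemma \ref{weier}.

\step{II}{An algebraic model of $B$} Let $\mathbb G$ be the Grassmannian of orthogonal projectors of $\R^a$ of rank $\dim N_x$. Define
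\[
\mathfrak B:=\{(x,\Pi)\in Y\times\mathbb G:\ \Pi e'(x)-e'(x)\Pi=0,\ \Pi s'(x)=0\}.
\]
This is the zero set of a section of a $\Q$-bundle. Its fiber at $(x,\Pi)$ is the direct sum of $\operatorname{im}\Pi$ and the space of skew matrices that exchange $\operatorname{im}\Pi$ and $\ker\Pi$.

Let $\Pi_x$ be the projector onto $N_x$. The analogous section built from $e,s$ vanishes transversely along $\{(x,\Pi_x):x\in B\}$. Indeed, the derivative of its first component in $\Pi$ is invertible. The derivative of its second component is zero in $\Pi$ and invertible along $N_x$. By the implicit function theorem, there is an embedding $\beta$ of $B$ onto an open and closed subset $B'$ of $\mathfrak B$. It is close to $x\mapsto(x,\Pi_x)$ and has the same $k$-jet along $L_1\cup L_2$. On $L_i$, the map $x\mapsto\Pi_x$ is $\Q$-regular, because $e$ is $\Q$-regular of constant rank there. So $\beta$ maps $L_i$ $\Q$-biregularly onto a $\Q$-algebraic set.

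\step{III}{Cutting} Take a smooth function on $Y\times\mathbb G$ equal to $t$ near $B'$ and to $1$ on $\mathfrak B\setminus B'$. Approximate it by $t'$, using Lemma \ref{weier} with the sets $\beta(L_i)$. Choose an integer $R$ such that $B'$ lies in the open ball of radius $R$. We may assume that $t'>0$ at the points $z\in\mathfrak B\setminus B'$ with $|z|\leq2R$.

Let $r$ be a rational equation of $\beta(L_1\cup L_2)$, and add $r^{2k+2}(|z|/R)^{2b}$ to $t'$. For large $b$, this term is small near $B'$. It also makes $t'$ positive for $|z|\geq2R$, because $t'/r^{2k+2}$ has polynomial growth there.

Now $\mathfrak B\cap\{t'=0\}$ is contained in $B'$ and is a $\Q$-manifold by (Q1). It equals $\{\beta(x,\tau(x)):x\in C\sqcup P\}$, where $\tau$ is small and has zero $k$-jet along $L\cup P$. By (Q2), removing $\beta(L_2)$ leaves a $\Q$-manifold $C'$. Take $j(x):=\beta(x,\tau(x))$, and let $f'$ be the projection to $Z$.
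\end{proof}

\subsection{A bordism criterion}
Let $Z$ be a $\Q$-manifold and $A\subset H_*(Z)$ a graded subspace. A map $f:C\to Z$ from a compact manifold is \emph{of type $A$} if $f_*(w\cap[C])\in A$ for every monomial $w$ in the Stiefel--Whitney classes of $C$, including $w=1$. This depends only on the bordism class of $f$.

\begin{lem}\label{bordism}
Suppose that $A$ is spanned by the classes of $\Q$-regular maps of type $A$ from $\Q$-manifolds. Then every map of type $A$ is bordant to a $\Q$-regular map from a $\Q$-manifold.
\end{lem}
\begin{proof}
Choose such maps representing a basis of $A$. Complete them to maps $g_i:P_i\to Z$ representing a basis of $H_*(Z)$. The $g_i$ form a basis of the unoriented bordism of $Z$ over the bordism ring \cite[\S17]{CF}. So a given map $f:C\to Z$ of type $A$ is bordant to a sum of maps $N_i\times P_i\to Z$. The terms coming from $A$ are of type $A$, hence so is the sum of the others.

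Suppose that one of these other terms has $N_i$ not null-bordant. Let $j$ be the largest dimension of $P_i$ among such terms. For every $w$ of degree $\dim C-j$, we get $\sum_i\langle w,[N_i]\rangle\,g_{i*}[P_i]\in A$, where the sum runs over these terms with $\dim P_i=j$. Hence all Stiefel--Whitney numbers of those $N_i$ vanish, contradicting Thom's theorem.

Only the terms coming from $A$ remain. The bordism ring is generated by projective spaces and Milnor hypersurfaces \cite{Mi}, which are $\Q$-manifolds.
\end{proof}

\section{Cells and monomial coordinates}\label{s:cells}

\emph{From here to Subsection \ref{ss:down}, the sets $X,X_1,\dots,X_l\subset\R^n$ are compact and arc-symmetric, with $X_i\subset X$.}

\subsection{The cells}
After a linear change of coordinates, there are finite sets $\F_k\subset\R[\x_1,\dots,\x_k]$, for $k=1,\dots,n$, with the following properties.
\begin{itemize}
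\item[(F1)] $\x_k\in\F_k$. Each $f\in\F_k$ is monic in $\x_k$, of degree $m_f\geq1$, and $f^\flat:=m_f^{-1}\partial_kf$ belongs to $\F_k\cup\{1\}$.
\item[(F2)] Let $\Pi_k:=\prod_{f\in\F_k}f$. For $x'\in\C^{k-1}$, the number of distinct complex roots of $\Pi_k(x',\cdot)$ depends only on which elements of $\F_{k-1}$ vanish at $x'$.
\item[(F3)] $X$ and the $X_i$ are described by sign conditions on $\F_n$.
\end{itemize}
They are built by descending induction, starting with polynomials that describe $X$ and the $X_i$. At level $k$, a generic linear change of $\x_1,\dots,\x_k$ makes the given nonconstant polynomials monic in $\x_k$, up to constant factors. This does not affect (F1) at higher levels. Add $\x_k$ and the normalized derivatives. Then pass to level $k-1$ with the nonconstant principal subresultant coefficients of $\Pi_k$ and $\partial_k\Pi_k$.

Put $\F:=\bigsqcup_k\F_k$. The map $g:=(f)_{f\in\F}:\R^n\to\R^\F$ is a closed embedding. A \emph{cell of $\R^k$} is a non-empty set obtained by prescribing the sign, in $\{-1,0,1\}$, of every element of $\F_1\cup\dots\cup\F_k$. Its \emph{support} is the set of those elements that do not vanish on it.

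By (F2), the distinct roots of $\Pi_k$ move continuously as long as the same elements of $\F_{k-1}$ vanish. Their multiplicities as roots of each $f\in\F_k$ are then locally constant. By Thom's lemma \cite[Prop.2.5.4]{BCR}, each cell of $\R^k$ is therefore either the graph of a real root, or a band bounded by consecutive real roots or by $\pm\infty$, over a cell of $\R^{k-1}$.

For $I\subset\F$, call a level $k$ \emph{free} if $\F_k\subset I$. Let $d_I$ be the number of free levels. A cell $c$ with support $I$ has dimension $d_I$. For $f$ in a free level, let $\epsilon_f$ be the sign of $ff^\flat$ on $c$. Define
\[
\Theta_c:\R^I\to\R^{d_I},\qquad(\Theta_cw)_k:=\sum_{f\in\F_k}\epsilon_fw_f\quad(k\text{ free}).
\]
Put $\Log y:=(\log|y_f|)_{f\in I}$ and $\tau_c:=\Theta_c\circ\Log\circ g|_c$. The component of $\tau_c$ of level $k$ depends only on $x_1,\dots,x_k$, and
\begin{equation}\label{mono}
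\partial_k(\tau_c)_k=\sum_{f\in\F_k}|\partial_kf/f|>0.
\end{equation}
The integral of the right-hand side diverges at both ends of each fiber of a band. Hence $\tau_c:c\to\R^{d_I}$ is a diffeomorphism, and $\exp\circ\,\tau_c$ is semialgebraic. Set
\[
G_c:=\Log\circ g\circ\tau_c^{-1}:\R^{d_I}\to\R^I,\qquad\text{so that }\Theta_c\circ G_c=\mathrm{id}.
\]

\begin{prop}\label{bounded}
Every derivative of $G_c$ of positive order is bounded.
\end{prop}
\begin{proof}
For $0<\eta<\pi$, let $\Omega_\eta$ be the tube $\{\tau\in\C^d:|\operatorname{Im}\tau_j|<\eta\text{ for all }j\}$. We first prove:
\begin{itemize}
\item[$(*)$] \emph{If $u$ is holomorphic and nowhere zero on $\Omega_\eta$, and algebraic over $\C(e^{\tau_1},\dots,e^{\tau_d})$, then each derivative of $\log u$ of positive order is bounded on $\Omega_{\eta/2}$.}
\end{itemize}
As a function of $e^\tau$, $u$ is a continuous algebraic function on a product of sectors, hence semialgebraic. So the sets $\{\pm\operatorname{Re}u>0\}$ and $\{\pm\operatorname{Im}u>0\}$ have finitely many components. On each of them, $\operatorname{Im}\log u$ oscillates by at most $\pi$. Thus, $\operatorname{Im}\log u$ is bounded, and $(*)$ follows from the Borel--Carath\'eodory and Cauchy estimates.

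It now suffices to prove the following by induction on $k$: \emph{for each cell $c$ of $\R^k$, the map $\tau_c^{-1}$ extends holomorphically to a tube on which no element of the support vanishes.}

Let $x'(\tau')$ be such an extension for the projection of $c$ to $\R^{k-1}$. By (F2), the distinct roots $a_1,\dots,a_r$ of $\Pi_k(x'(\tau'),\cdot)$ are holomorphic on the tube, never collide, and have constant multiplicity in each $f\in\F_k$. This settles the case of a graph.

Let $c$ be a band and fix a real point $\tau^0=(\tau'^0,\tau^0_k)$. Let $z_0$ be the last coordinate of $\tau_c^{-1}(\tau^0)$, and put $a_j^0:=a_j(\tau'^0)$. Number the roots so that $\delta:=|z_0-a_1^0|$ is minimal, and set
\[
z(\tau',\zeta):=z_0+a_1(\tau')-a_1^0+\delta\zeta.
\]
We have $|a_1^0-a_j^0|\leq2|z_0-a_j^0|$. Applying $(*)$ to the differences $a_1-a_j$, we obtain
\[
Q_j(\tau',\zeta):=\frac{z(\tau',\zeta)-a_j(\tau')}{z_0-a_j^0}=1+O(|\tau'-\tau'^0|+|\zeta|),
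\]
uniformly in $\tau^0$. So $|Q_j-1|<\frac12$ on a polydisc of fixed radius about $(\tau'^0,0)$. On this polydisc, $(\tau_c)_k-\tau_k^0$ continues as a fixed integer combination $\Lambda$ of the $\log Q_j$. In particular, $\Lambda$ is uniformly bounded.

Let $M$ be the value of \eqref{mono} at the given point. By (F1), $|\partial_k^jf|\leq M^j|f|$ there, for all $f\in\F_k$ and all $j$. Taylor's formula, applied to an $f$ that vanishes at $a_1^0$, gives $e^{M\delta}\geq2$. Hence $\partial_\zeta\Lambda(\tau'^0,0)=M\delta\geq\log2$.

The implicit function theorem now solves $\Lambda=\tau_k-\tau_k^0$ for $\zeta$ on a ball about $\tau^0$ whose radius is independent of $\tau^0$. The resulting extensions of $\tau_c^{-1}$ avoid the roots, and they glue by the identity theorem.
\end{proof}

\subsection{Recognizing $X$}
We let $w\in\R^I$ act on $\R^I\subset\R^\F$ by $\exp(w)y:=(e^{w_f}y_f)_f$.

\begin{prop}\label{recognize}
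For each cell $c\subset X$, with support $I$, let $\xi_c:c\to\R^I$ be a bounded map such that $\Theta_c\circ\xi_c\circ\tau_c^{-1}$ is a contraction. Put $Y_c:=\{\exp(\xi_c(x))g(x):x\in c\}$. Suppose that $Y:=\bigcup_cY_c\subset\R^\F$ is compact and semialgebraic. Then
\[
h_0:Y\to X,\qquad h_0(y):=\tau_c^{-1}(\Theta_c\Log y)\quad\text{for }y\in Y_c,
\]
is a semialgebraic homeomorphism, and $h_0(Y_c)=c$.
\end{prop}
\begin{proof}
The $Y_c$ are distinguished by the signs of their coordinates, so $h_0$ is well defined and semialgebraic. The identity plus a contraction is bijective, so $h_0:Y_c\to c$ is bijective. As $G_c$ is Lipschitz and $\xi_c$ is bounded, the nonzero coordinates of $y$ and $g(h_0(y))$ have ratios between two positive constants.

Let $y^\mu\in Y_c$ converge to $y\in Y_{c'}$, and let $x\in X$ be a cluster point of $h_0(y^\mu)$. By the bound on ratios, $g(x)$ and $y$ have the same signs, so $x\in c'$. Let $k$ be a free level of $c'$. Then $y_f\neq0$ for all $f\in\F_k$, so these $f$ have the same signs on $c$ and $c'$. Thus, $\Theta_c$ and $\Theta_{c'}$ have the same component of level $k$. Passing to the limit in that component gives $\tau_{c'}(x)_k=(\Theta_{c'}\Log y)_k$. Hence $x=h_0(y)$. So $h_0$ is a continuous bijection between compact sets, as required.
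\end{proof}

\section{Toric compactifications of the cells}\label{s:toric}

\subsection{The toric varieties}
For each cell $c\subset X$ and each $f$ in its support, fix a nonzero polynomial $F_{c,f}$ such that $F_{c,f}(e^\tau,e^{G_c(\tau)_f})=0$ for all $\tau$. By induction on $|I|$, choose for each $I\subset\F$ a smooth projective fan $\Sigma_I$ in $\R^I$, for the lattice $\Z^I$, such that:
\begin{itemize}
\item[(T1)] $\Sigma_I$ refines the arrangement of the hyperplanes $w_f=0$ and $w_f=w_{f'}$.
\item[(T2)] For $J\subset I$, the projection $\R^I\to\R^J$ maps each cone into a cone of $\Sigma_J$.
\item[(T3)] For each free level $k$, the function $\min_{f\in\F_k}(w_{f^\flat}-w_f)$ is linear on each cone. Here $w_{f^\flat}:=0$ if $f^\flat=1$.
\item[(T4)] For each cell $c\subset X$ with support $I$ and each $f\in I$, the minimum of $\langle\alpha,(\Theta_cw,w_f)\rangle$ over the exponents $\alpha$ of $F_{c,f}$ is linear on each cone.
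\end{itemize}
Any smooth projective refinement of a large enough rational hyperplane arrangement will do.

Let $T_I$ be the set of real points of the toric variety of $\Sigma_I$. It is a $\Q$-manifold, on which $\R^I$ acts through $\exp$. By (T2), there are compatible toric maps $\pi_J:T_I\to T_J$. Write $O_\sigma$ for the orbit of a cone $\sigma$. For a ray $\rho$ with primitive generator $e_\rho$, put
\[
D_\rho:=\ol{O_\rho},\qquad J(\rho):=\{f\in I:(e_\rho)_f=0\}.
\]
Call a cone \emph{positive} if it lies in $\R^I_{\geq0}$. The orbits of the positive cones form an open set $T_I^+$. The inclusion of the torus extends to a proper $\Q$-regular map $y_I:T_I^+\to\R^I\subset\R^\F$, and
\begin{equation}\label{yy}
y_I=y_{J(\rho)}\circ\pi_{J(\rho)}\quad\text{on }D_\rho\cap T_I^+.
\end{equation}

\begin{lem}\label{chain}
If $\rho,\rho'$ are rays of a positive cone of $\Sigma_I$, then one of $J:=J(\rho)$ and $J':=J(\rho')$ contains the other. If $J\subsetneq J'$, then $\pi_{J'}(D_\rho)\subset D_{\rho''}$ for a ray $\rho''$ of $\Sigma_{J'}$ with $J(\rho'')=J$.
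\end{lem}
\begin{proof}
By (T1), the coordinates are ordered in a fixed way on the cone, and $J,J'$ are initial segments. If $J\subsetneq J'$, the projection of $e_\rho$ to $\R^{J'}$ lies in the relative interior of a nonzero positive cone. Then $J$ is the intersection of the sets $J(\rho'')$ over the rays of that cone. These sets are nested, so one of them equals $J$.
\end{proof}

\subsection{The closures are manifolds}
A $C^1$ submanifold $V\subset T_I$ is \emph{transverse} if it is transverse to every orbit. This means that the infinitesimal action maps $\R^I$ onto the normal space of $V$ at each $v\in V$. We denote its kernel by $L_v$.

Let $X^I$ be the union of the cells in $X$ with support $I$. For an odd positive integer $\kappa$, put $g_\kappa:=(f^{1/\kappa})_{f\in\F}$. Let $V_I$ be the closure of $g_\kappa(X^I)$ in $T_I$. As $X$ is compact, $V_I\subset T_I^+$, and $V_I$ meets the torus exactly in $g_\kappa(X^I)$.

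\begin{thm}\label{toric}
For $\kappa$ large enough and every $I$, we have:
\begin{itemize}
\item[(i)] $V_I$ is empty or a compact transverse $C^1$ submanifold of dimension $d_I$.
\item[(ii)] The connected components of each $V_I\cap O_\sigma$ are contractible.
\item[(iii)] $\pi_{J(\rho)}(V_I\cap D_\rho)\subset V_{J(\rho)}$ for every ray $\rho$.
\item[(iv)] The closure of $g_\kappa(X_i\cap X^I)$ is a union of connected components of $V_I$.
\end{itemize}
\end{thm}
\begin{proof}
In the first three steps we take $\kappa=1$. Let $c\subset X$ be a cell with support $I$. Put $d:=d_I$, and let $\bar c$ be the closure of $g(c)$ in $T_I$.

\step{I}{Limits of translates} Suppose that $\bar c$ meets $O_\sigma$, where $\sigma$ has generators $e_1,\dots,e_k$. Use monomial coordinates $(s,z)\in\R^k\times(\R^*)^{|I|-k}$ on the affine chart of $\sigma$, with signs chosen so that they are positive on $g(c)$. For $a\in(0,1)^k$, put
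\[
c^a:=\{(s_1/a_1,\dots,s_k/a_k,z):(s,z)\in g(c)\}.
\]
Let $\mathcal G$ be the space of smooth maps $H:\R^d\to\R^I$ with $\Theta_c\circ H=\mathrm{id}$, whose derivatives satisfy the bounds of Proposition \ref{bounded}. By Arzel\`a--Ascoli, $H\mapsto H(0)$ is proper on $\mathcal G$. Translation of images defines an action of $\R^I$ on $\mathcal G$, and $\Log c^a$ is the image of some $H^a\in\mathcal G$.

By (T4), some exponents $\alpha$ of $F_{c,f}$ minimize $\langle\alpha,(\Theta_ce_j,(e_j)_f)\rangle$ for all $j$ simultaneously. Let $F^\sigma_{c,f}\neq0$ be the sum of the corresponding terms. Every cluster point $H\in\mathcal G$ of $H^a$, as $a\to0$, satisfies
\[
F^\sigma_{c,f}(e^\tau,e^{H(\tau)_f})=0\quad\text{for all $\tau$ and all }f\in I.
\]
These equations have finitely many continuous solutions $H$. Indeed, over each component of a dense open semialgebraic set of values of $e^\tau$, the roots form finitely many disjoint graphs. The set of solutions in $\mathcal G$ is invariant under the connected group $\operatorname{span}\sigma$. So each solution is invariant.

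In the one-point compactification of $\mathcal G$, the cluster set of $H^a$ is connected and finite. It contains a point of $\mathcal G$: take for $a$ the $s$-coordinates of a sequence in $g(c)$ that converges to a point of $O_\sigma$. Hence $H^a$ converges in $\mathcal G$. In other words,
\begin{equation}\label{limit}
c^a\longrightarrow\R_{>0}^k\times c_\sigma\quad\text{as }a\to0,
\end{equation}
smoothly on compact sets, where $c_\sigma$ is a closed submanifold of $O_\sigma$. It follows that $c_\sigma=\bar c\cap O_\sigma$. As $\R^k\times c_\sigma\cong\R^d$, the manifold $c_\sigma$ is contractible of dimension $d-k$.

\step{II}{Local graphs} Let $p\in c_\sigma$. Split $z=(z',z'')$ so that $c_\sigma$ is a graph over $z'$ near $p$. Apply \eqref{limit} near the point $(1,\dots,1,z(p))$. We find that, near $p$, the set $g(c)$ is a graph $z''=u(s,z')$ over $(0,\varepsilon)^k\times B$, where $B$ is a ball. As $s\to0$, the functions $u$ and $\partial_{z'}u$ converge uniformly, and $s_j\partial_{s_j}u\to0$.

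The same argument applies at every point of $\bar c$ near $p$, with a face of $\sigma$ in place of $\sigma$. The dependent variables $z''$ can be kept, since the derivatives just listed are bounded. Consequently, $u$, $\partial_{z'}u$ and $s_j\partial_{s_j}u$ extend continuously to $[0,\varepsilon)^k\times B$, and $s_j\partial_{s_j}u=0$ on $\{s_j=0\}$. In particular, $\bar c\cap O_\rho$ is dense in $\bar c\cap D_\rho$ for every ray $\rho$.

\step{III}{Reflection} Let $p\in\bar c\cap O_\rho$ and $e:=e_\rho$. In the chart of $\rho$, let $y^0$ be the point $(1,z(p))$. Consider the bounded semialgebraic curve
\[
x(t):=\tau_c^{-1}\big(\Theta_c\Log y^0+(\log t)\Theta_ce\big),\qquad t>0.
\]
By \eqref{limit}, $t^{-e_f}f(x(t))\to y_f^0\neq0$ for $f\in I$. Write $x(t)=\gamma(t^{1/b})$, with $\gamma$ analytic near $0$ and $b\geq1$ minimal. By arc-symmetry, $\gamma(\lambda)\in X$ for small $\lambda$ of either sign. Moreover,
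\[
f(\gamma(\lambda))=y^0_f\lambda^{be_f}(1+O(\lambda))\ \text{ if }f\in I,\qquad f\circ\gamma=0\ \text{ if }f\notin I.
\]

Suppose that $b$ is even. Then $\gamma(\lambda)\in c$ for both signs of $\lambda$. The components of $\exp\circ\,\tau_c\circ\gamma$ are meromorphic in $\lambda$, and are constant multiples of powers of $\lambda^b$. So they are even. As $\tau_c$ is injective, $\gamma$ is even, which contradicts the minimality of $b$.

Thus, $b$ is odd. For $\lambda<0$, the point $\gamma(\lambda)$ lies in the cell $c'$ whose signs are those of $c$ multiplied by $(-1)^e$, and $g(\gamma(\lambda))\to p$. Hence $c'\subset X$ and $p\in\bar c'$. By symmetry and Step II, $\bar c\cap D_\rho=\bar c'\cap D_\rho$.

Return to $p\in c_\sigma$. A cell is determined by its signs, so each of the $2^k$ orthants at $p$ contains exactly one cell of $X^I$. The corresponding functions $u$ agree on common faces. Near $p$, the closure of $g(X^I)$ is therefore the graph of a continuous semialgebraic map $u$ on $(-\varepsilon,\varepsilon)^k\times B$.

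\step{IV}{Odd roots} The $\kappa$-th power map is a homeomorphism of $T_I$ that raises each chart coordinate to the power $\kappa$. So $V_I$ is locally the graph of $u(s^\kappa,z'^\kappa)^{1/\kappa}$, and the coordinates $z$ stay away from zero. By \L ojasiewicz's inequality, $|s_j\partial_{s_j}u|\leq\mathrm{const}\cdot|s_j|^\alpha$ for some $\alpha>0$. If $\kappa\alpha>1$, the $s_j$-derivative of $u(s^\kappa,z'^\kappa)$ tends to zero as $s_j\to0$. The derivatives tangent to $\{s_j=0\}$ have the same limit from both sides, namely the derivatives of the restriction. So the graph is $C^1$. It is transverse, because $s$ is part of its coordinates. Finitely many charts suffice, which proves (i).

The components of $V_I\cap O_\sigma$ are homeomorphic to the $c_\sigma$, so (ii) holds. As $g_\kappa(X)$ is closed, $y_I$ maps $V_I\cap O_\rho$ into $g_\kappa(X^{J(\rho)})$. By \eqref{yy} and density, this gives (iii). Finally, (i) also holds for $X_i$, and this gives (iv).
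\end{proof}

\emph{From now on, $\kappa$ is fixed.}

\begin{prop}\label{normal}
We have:
\begin{itemize}
\item[(i)] There is a $\Q$-bundle $\nu_I\subset T_I\times\R^I$ such that $\nu_I(v)\oplus L_v=\R^I$ for all $v\in V_I$. In particular, $\nu_I$ restricts to the normal bundle of $V_I$.
\item[(ii)] If $V_I$ meets $O_\sigma$, $J\subset I$ and $\pi_J(O_\sigma)=O_{\sigma'}$, then $d_I-\dim\sigma\geq d_J-\dim\sigma'$.
\end{itemize}
\end{prop}
\begin{proof}
(i) For a free level $k$ and a point $y$ of the torus, let $\lambda_k(y)\subset\R^{\F_k}$ be the line spanned by $(m_f(y_{f^\flat}/y_f)^\kappa)_{f\in\F_k}$. Here $y_{f^\flat}:=1$ if $f^\flat=1$. By (T3), $\lambda_k$ extends to a $\Q$-bundle on $T_I$. Let $\nu_I$ be the orthogonal complement of $\bigoplus_k\lambda_k$ in $\R^I$.

At a point $v$ of $g_\kappa(c)$, the vectors $w^k:=\partial G_c/\partial\tau_k$ form a basis of $L_v$, and $\Theta_c$ maps it to the standard basis. The components of $w^k$ of level $<k$ vanish. Its component of level $k$ is proportional to $(\partial_kf/f)_f$, so it lies in $\lambda_k(v)$. These vectors are bounded. Passing to a limit, we get a basis with the same properties at every $v\in V_I$. The component of level $k$ of $w^k$ is nonzero, because $(\Theta_cw^k)_k=1$. Hence the orthogonal projection $L_v\to\bigoplus_k\lambda_k(v)$ is triangular and invertible.

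(ii) Let $v\in V_I\cap O_\sigma$. The $d_J$ components of $\Theta_c$ whose level is free for $J$ factor through $\R^J$, and they are independent on $L_v$. So $L_v\to\R^J$ has rank $\geq d_J$. It maps $\operatorname{span}\sigma\subset L_v$ into $\operatorname{span}\sigma'$. The induced map of quotients therefore has rank $\geq d_J-\dim\sigma'$, and its source has dimension $d_I-\dim\sigma$.
\end{proof}

\section{Algebraization over $\Q$}\label{s:alg}

\subsection{Systems of transverse manifolds}
\emph{All submanifolds $U\subset T_I$ in this section are compact and $C^1$-close to $V_I$.}

Such a $U$ lies in $T_I^+$, is transverse, and has normal bundle $\nu_I|_U$. The map $(u,w)\mapsto\exp(-w)u$, for small $w\in\nu_I(u)$, is a tubular neighborhood of $U$. Its inverse provides a map $\xi_U$, defined near $U$ with values in $\R^I$, such that
\begin{equation}\label{xi}
\exp(\xi_U(y))y\in U,\qquad\xi_U|_U=0.
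\end{equation}
If $U$ is $C^r$, so is $\xi_U$, and it depends continuously on $U$ in the $C^r$ topology. The map $v\mapsto\exp(\xi_U(v))v$ is a $C^1$ diffeomorphism $V_I\to U$ that preserves orbits.

A \emph{stratum of $U$ over $\sigma$} is a connected component $C$ of $U\cap\ol{O_\sigma}$. It is a compact manifold of dimension $d_I-\dim\sigma$, and its normal bundle in $\ol{O_\sigma}$ is $\nu_I|_C$. The set $\partial C:=C\setminus O_\sigma$ is a union of strata of codimension one in $C$, in general position. By Theorem \ref{toric}(ii), $\partial C\neq\varnothing$ if $\dim C>0$. Hence \emph{every stratum contains a stratum of dimension zero}. For an embedding $q:M\to T_I$ with image $U$, we transport the strata to $M$ and put $M^\rho:=q^{-1}(D_\rho)$.

\begin{defn}
A family $(U_I)$ of such submanifolds is a \emph{system} if $\pi_{J(\rho)}(U_I\cap D_\rho)\subset U_{J(\rho)}$ for all $I$ and $\rho$. An \emph{algebraic system} is a family of smooth embeddings $q_I:M_I\to T_I$, whose images form a system, such that:
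\begin{itemize}
\item[(A1)] $M_I$ and all its strata are $\Q$-manifolds, and the strata of dimension zero are rational points.
\item[(A2)] $q_I$ is $\Q$-regular.
\item[(A3)] For each ray $\rho$, with $J=J(\rho)$, the map $p_\rho:=q_J^{-1}\circ\pi_J\circ q_I:M_I^\rho\to M_J$ is $\Q$-regular on each component of $M_I^\rho$.\fin
\end{itemize}
\end{defn}

\begin{thm}\label{algsys}
There are algebraic systems whose images are arbitrarily $C^1$-close to $(V_I)$.
\end{thm}

The proof needs a way to spread a perturbation of some strata to the whole manifold. Fix $I$, and a smooth manifold $M$ whose strata are defined by a smooth embedding in $T_I$. Let $\Lambda$ be a union of strata. For maps on $\Lambda$, smoothness and convergence are understood on each stratum.

A map $q:\Lambda\to T_I$ is \emph{adapted} if $q(\Lambda\cap M^\rho)\subset D_\rho$ for all $\rho$. It is \emph{attached} to a system $(U_J)_{J\subsetneq I}$ if, in addition, $\pi_{J(\rho)}(q(\Lambda\cap M^\rho))\subset U_{J(\rho)}$. An adapted map on $M$ that is $C^1$-close to an embedding defining the strata is again such an embedding.

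\begin{lem}\label{extend}
Let $q:M\to T_I$ be a $C^r$ embedding defining the strata, with $r\in\{1,\infty\}$.
\begin{itemize}
\item[(i)] Let $r=\infty$. If smooth adapted maps $q^\mu:\Lambda\to T_I$ converge to $q|_\Lambda$, then for large $\mu$ they extend to smooth adapted maps on $M$ that converge to $q$.
\item[(ii)] Let $q$ be attached to $(U_J)$, and let $(U_J^\mu)$ be smooth systems converging to $(U_J)$ in $C^r$. Let $q^\mu:M\to T_I$ be smooth adapted maps converging to $q$ in $C^r$, with $q^\mu|_\Lambda$ attached to $(U_J^\mu)$. For large $\mu$, they can be changed outside $\Lambda$ into smooth maps attached to $(U_J^\mu)$ that still converge to $q$ in $C^r$.
\end{itemize}
\end{lem}
\begin{proof}
In suitable charts of $M$, the $M^\rho$ are coordinate hyperplanes and $\Lambda$ is a union of coordinate subspaces. Let $P_1,\dots,P_a$ be the coordinate projections onto these subspaces. A function $\varphi$ on $\Lambda$ is extended by
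\[
\sum_{\varnothing\neq S\subset\{1,\dots,a\}}(-1)^{|S|-1}\,\varphi\circ\prod_{i\in S}P_i.
\]
With a partition of unity, this gives a linear extension operator that is continuous in every $C^r$ topology. If $\varphi$ vanishes on $\Lambda\cap M^\rho$, its extension vanishes on $M^\rho$.

(i) Choose a Riemannian metric on $T_I$ invariant under $\{\pm1\}^I$. Each $D_\rho$ is a component of the fixed set of $(-1)^{e_\rho}$, so it is totally geodesic. On $\Lambda$, write $q^\mu$ as the Riemannian exponential of a small vector field along $q$. This field is tangent to $D_\rho$ over $\Lambda\cap M^\rho$. Extend its components in toric charts by the formula above, patch, and exponentiate. The tangency conditions are preserved.

(ii) Put $M(J):=\bigcup_{J(\rho)=J}M^\rho$. We treat the sets $J$ in order of non-increasing cardinality. On $M(J)$, define
\[
\delta^\mu:=\xi_{U_J^\mu}\circ\pi_J\circ q^\mu,
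\]
with values in $\R^J\subset\R^I$. It tends to zero in $C^r$ and vanishes on $\Lambda\cap M(J)$. Suppose that $J'$ has already been treated and that $v\in M(J)\cap M(J')$. By Lemma \ref{chain}, $J\subsetneq J'$ and $\pi_{J'}(q^\mu(v))\in U^\mu_{J'}\cap D_{\rho''}$, with $J(\rho'')=J$. As $(U^\mu_J)$ is a system, $\delta^\mu(v)=0$.

We can therefore extend $\delta^\mu$ by zero to $\Lambda$ and to the earlier $M(J')$, and then extend it to $M$. Replace $q^\mu$ by $\exp(\delta^\mu)q^\mu$. The new map is adapted and is unchanged on $\Lambda$ and on the earlier $M(J')$. By \eqref{xi}, it satisfies the required condition for $J$.
\end{proof}

\subsection{Proof of Theorem \ref{algsys}}
We add the sets $I$ one at a time, in order of non-decreasing cardinality. Suppose that, for the earlier sets $J$, we have a sequence of algebraic systems whose images converge to the $V_J$ in $C^1$.

Choose a smooth submanifold $M\subset T_I$ that is $C^1$-close to $V_I$. The $C^1$ embedding $v\mapsto\exp(\xi_{V_I}(v))v$ of $M$ has image $V_I$, so it is attached to $(V_J)$ by Theorem \ref{toric}(iii). Smoothing $\xi_{V_I}|_M$, we approximate it in $C^1$ by smooth adapted maps. By Lemma \ref{extend}(ii) with $\Lambda=\varnothing$, we may assume that these maps are attached to our algebraic systems. It remains to prove:

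\smallskip
\emph{Let $q:M\to T_I$ be a smooth embedding attached to a fixed algebraic system $(q_J:M_J\to T_J)_{J\subsetneq I}$. After an arbitrarily small perturbation of $q$ among attached maps, $M$ can be identified with a $\Q$-manifold so that \textup{(A1)--(A3)} hold.}
\smallskip

For a stratum $C$ over $\sigma\neq0$, let $J$ be the largest of the sets $J(\rho)$, for $\rho$ a ray of $\sigma$. Put
\[
p_C:=q_J^{-1}\circ\pi_J\circ q|_C.
\]
Write $\pi_J(O_\sigma)=O_{\sigma'}$, and let $E$ be the stratum of $M_J$ over $\sigma'$ that contains $p_C(C)$. For $\sigma=0$, take $J:=\varnothing$, and let $E$ be the point $T_\varnothing$, with $q_J$ the identity. As $\Z^I\to\Z^J$ is onto, $O_\sigma\to O_{\sigma'}$ is a split surjection of split tori.

We treat the strata in order of non-decreasing dimension. Each treated stratum $C$ will be identified with a $\Q$-manifold so that $q|_C$ and $p_C$ are $\Q$-regular, and so that its substrata are embedded $\Q$-biregularly as $\Q$-algebraic subsets. Let $\Lambda$ be the union of the treated strata, and let $C$ be the next one. Then $\partial C\subset\Lambda$. Define
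\[
Z:=\ol{O_\sigma}\times E,\qquad W:=\{(y,v)\in Z:\pi_J(y)=q_J(v)\}.
\]
The map $\pi_J$ is equivariant, and $q_J(E)$ is transverse to the orbits in $\ol{O_{\sigma'}}$. So $W$ is a $\Q$-manifold by (Q1).

It suffices to make $(q,p_C):C\to W$ $\Q$-regular by a small perturbation that fixes its restriction to $\partial C$. Indeed, the perturbed map on $\Lambda\cup C$ is then attached, by Lemma \ref{chain}. The two parts of Lemma \ref{extend} extend it to a small attached perturbation of $q$ on $M$.

If $C$ is a point, Proposition \ref{normal}(ii) gives $\dim E=0$, so $E$ is a rational point. The fiber of $O_\sigma\to O_{\sigma'}$ over $q_J(E)$ has dense rational points. Move $q(C)$ to one of them, and identify $C$ with it. From now on, $\dim C>0$.

\step{I}{Making $C$ $\Q$-regular along $\partial C$} The map $p_C$ is $\Q$-regular on each stratum $C_1\subset\partial C$. Indeed, by Lemma \ref{chain}, it is either $p_{C_1}$, or $p_{C_1}$ followed by a map $p_{\rho''}$ of the given algebraic system.

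Take a coordinate function of some stratum $C_1\subset\partial C$. Applying Lemma \ref{glue} to the other strata in order of dimension, extend it to a function on $\partial C$ that is $\Q$-regular on every stratum. Then extend it smoothly to $C$. All these functions, together with $|J|$ zero functions, form a map $\psi:C\to\R^N$. Embed $C$ in $W\times\R^N$ by $(q,p_C,\psi)$. Each $C_1$ becomes the graph of a $\Q$-regular map, so $\partial C$ becomes a finite union of $\Q$-manifolds.

The first projection embeds $W$ smoothly in $\ol{O_\sigma}$, with normal bundle $\pi_J^*\nu_J$. The normal bundle of $C$ in $\ol{O_\sigma}$ is $\nu_I|_C$. So the normal bundle of $C$ in $W\times\R^N$ is the pullback of the $\Q$-bundle
\[
\nu_I\oplus\pi_J^*\nu_J^\perp\oplus\R^{N-|J|}.
\]
By Lemma \ref{nash}, after a small perturbation fixing $\partial C$, we may assume that $C$ is $\Q$-regular along $\partial C$ in $W\times\R^N$. Adding the equations of $W$, the same holds in $Z\times\R^N$.

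\step{II}{The bordism class} The homology of the real locus of a smooth projective toric variety is spanned by the classes of orbit closures \cite{DJ}. Let $S$ be any stratum, of $M$ or of $M_J$, over a cone $\omega$. We use two facts.
\begin{itemize}
\item[(a)] If $\alpha\in H^*(\ol{O_\omega})$, then $\alpha|_S\cap[S]$ is a sum of classes of strata contained in $S$. This follows from transversality.
\item[(b)] The Stiefel--Whitney classes of $S$ are restrictions of classes of $\ol{O_\omega}$. This holds because the normal bundle of $S$ extends to $\ol{O_\omega}$.
\end{itemize}
Let $A'\subset H_*(E)$ be spanned by the classes of the strata $S\subset E$. Put $A:=H_*(\ol{O_\sigma})\otimes A'\subset H_*(Z)$. This space is spanned by the products of an orbit closure with such an $S$. These products are $\Q$-manifolds, and their inclusions in $Z$ are of type $A$ by (a) and (b).

Let $w$ be a monomial in the Stiefel--Whitney classes of $C$, and let $\alpha\in H^*(\ol{O_\sigma})$. By (a) and (b), $(q^*\alpha\cup w)\cap[C]$ is a sum of classes of strata $C_1\subset C$. By Proposition \ref{normal}(ii), $p_C$ maps $C_1$ into a stratum $S\subset E$ with $\dim S\leq\dim C_1$. So $p_{C*}[C_1]$ is $0$ or $[S]$, and it lies in $A'$. By the K\"unneth formula, $(q,p_C):C\to Z$ is of type $A$. By Lemma \ref{bordism}, it is bordant to a $\Q$-regular map.

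\step{III}{Returning to $W$} Apply Proposition \ref{tognoli} with $L:=\partial C$ and $k$ large. It identifies $C$ with a $\Q$-manifold, compatibly with the substrata. It also gives a $\Q$-regular map $(q',p'):C\to Z$ that is close to $(q,p_C)$ and has the same $k$-jet along $\partial C$. Its image need not lie in $W$, and we correct this by the torus action.

Work near a point of $C$. Let $\chi$ be one of the monomial coordinates of a toric chart of $\ol{O_{\sigma'}}$ around its image. By transversality,
\[
\chi\circ\pi_J\circ q=\chi\circ q_J\circ p_C
\]
is a unit times a monomial in local equations of the components of $\partial C$. The exponents depend only on the fans, and we take $k$ larger than all of them. A small function with zero $k$-jet along $\partial C$ is the product of such a monomial with a small smooth function that vanishes on $\partial C$. Hence $\chi\circ\pi_J\circ q'$ and $\chi\circ q_J\circ p'$ both differ from $\chi\circ\pi_J\circ q$ by a smooth factor that is close to $1$ and equal to $1$ on $\partial C$.

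It follows that the quotient $(q_J\circ p')/(\pi_J\circ q')$, taken in the torus $O_{\sigma'}$ over $C\setminus\partial C$, extends to a smooth map $u:C\to O_{\sigma'}$. This map is close to $1$ and equal to $1$ on $\partial C$. It is $\Q$-regular by (Q3). Lift it to $\tilde u:C\to O_\sigma$ by a homomorphic section. Then $(\tilde uq',p')$ is a $\Q$-regular map from $C$ to $W$. It is close to $(q,p_C)$ and agrees with it on $\partial C$, as required.

When all strata have been treated, let $M_I$ be the disjoint union of the strata over the zero cone, and let $q_I:=q$. Conditions (A1)--(A3) hold by construction.\qed

\section{Blowing down}\label{s:down}

\subsection{The algebraic set of an algebraic system}\label{ss:down}
Fix an algebraic system close to $(V_I)$. Define $y:\bigsqcup_IM_I\to\R^\F$ on $M_I$ as the coordinatewise $\kappa$-th power of $y_I\circ q_I$. In this subsection, $C$ ranges over the connected components of the $M_I$, and $C^\circ:=C\setminus\partial C$. The map $y$ is injective on $\bigsqcup_CC^\circ$. By \eqref{yy}, $y=y\circ p_\rho$ on $M_I^\rho$. Hence the image $Y$ of $y$, which is compact and semialgebraic, equals $\bigsqcup_Cy(C^\circ)$.

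\begin{lem}\label{YX}
If the system is close enough to $(V_I)$, there is a semialgebraic homeomorphism $h_0:Y\to X$ such that each $h_0^{-1}(X_i)$ is a union of sets $y(C^\circ)$.
\end{lem}
\begin{proof}
We have $q_I(M_I)=\{\exp(\xi(v))v:v\in V_I\}$, where $\xi:V_I\to\R^I$ is $C^1$-small. So $Y$ has the form considered in Proposition \ref{recognize}, with $\xi_c:=\kappa\,\xi\circ g_\kappa|_c$. On $g_\kappa(c)$, the vector field $\partial/\partial\tau_k$ is the infinitesimal action of $\kappa^{-1}\partial G_c/\partial\tau_k$. By Proposition \ref{bounded}, it has bounded length in the compact manifold $T_I$. Thus, $\xi_c\circ\tau_c^{-1}$ has small derivative, and Proposition \ref{recognize} applies. The assertion on $X_i$ follows from Theorem \ref{toric}(iv).
\end{proof}

The set $Y$ need not be Zariski closed. We lift it by a variant of the blowing down of \cite[\S2.6]{AK2}.

\begin{prop}\label{down}
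There are $\Q$-regular maps $b_C:C\to\R^\F\times\R^N$, with first component $y$, such that the sets $S_C:=b_C(C^\circ)$ have the following properties.
\begin{itemize}
\item[(i)] $Y':=\bigcup_CS_C$ is compact and projects homeomorphically onto $Y$.
\item[(ii)] Each $S_C$ is defined over $\Q$, and every compact union of sets $S_C$ is algebraic.
\end{itemize}
\end{prop}
\begin{proof}
We add the components in order of non-decreasing $|I|$, enlarging $N$ as we go. We maintain two properties: the union $Y'$ of the sets $S_C$ built so far contains every $b_C(C)$, and every compact union of these sets is $\Q$-algebraic. The first projection is injective on $Y'$, because $y$ is injective on $\bigsqcup_CC^\circ$.

Let $C$ be the next component. On each component of $C\cap M_I^\rho$, compose $p_\rho$ with the appropriate map $b_{C'}$ already built. These maps are $\Q$-regular, take values in $Y'$ and have first component $y$. So they agree on overlaps. By Lemma \ref{glue}, they extend to a $\Q$-regular map $F$ on $C$ with first component $y$.

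Let $Y^-$ be the smallest compact union of earlier sets $S_{C'}$ that contains $F(\partial C)$. Choose polynomials $r$ and $a$ over $\Q$ with zero sets $Y^-$ and $\partial C$. By (Q4), we may assume that $C$ lies in a unit sphere. Put $\Delta(z,w):=r(z)^2+w^2$ and
\[
b_C(v):=\big(F(v),\ a(v),\ \Delta(F(v),a(v))\,v\big).
\]
Extend the earlier maps by zero coordinates. Then $b_C(\partial C)\subset Y^-$. Moreover, $Y^-\cup S_C$ is the set of points $(z,w,u)$ such that $|u|^2=\Delta^2$ and
\[
\Delta=0\quad\text{or}\quad(u/\Delta,z,w)\text{ lies in the graph of }(F,a)\text{ over }C.
\]
Clearing denominators shows that $Y^-\cup S_C$ is $\Q$-algebraic.

A compact union that includes $S_C$ meets the previous $Y'$ in a compact union containing $F(\partial C)$, and hence containing $Y^-$. So it is the union of an earlier $\Q$-algebraic set with $Y^-\cup S_C$. This completes the induction and proves (i).

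Each $C$ is a connected $\Q$-manifold that contains a stratum of dimension zero, which is a rational point. By Lemma \ref{overQ}, $S_C$ is defined over $\Q$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{ss:proof}
Suppose first that the sets are compact and arc-symmetric. Lemma \ref{YX} and Proposition \ref{down} give a semialgebraic homeomorphism $h':X\to Y'$. It maps $X$ and each $X_i$ onto compact unions of sets $S_C$. These unions are algebraic and defined over $\Q$.

Suppose next that the sets are algebraic. Embed $\R^n$ in the sphere by inverse stereographic projection. Apply the previous case to the compact algebraic set $X\cup\{\infty\}$, with the subsets $X_i\cup\{\infty\}$ and $\{\infty\}$. The image $o$ of $\infty$ is defined over $\Q$, so it is a rational point. Remove it and compose with $z\mapsto(z,|z-o|^{-2})$. The images of $X$ and of the $X_i$ are algebraic. They are $\Q$-regular images of unions of sets $S_C$, so they are defined over $\Q$ by Lemma \ref{overQ}.

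In both cases, we have a map $h':X\to\R^N$ with the required properties, for some $N$. Let $\psi:X\to\R^m$ be continuous and let $X_0\subset X$ be compact. Choose a polynomial map $P:\R^N\to\R^m$ over $\Q$ such that $P\circ h'$ is close to $\psi$ on $X_0$. Let $X''\subset\R^m\times\R^N$ be the image of $(P\circ h',h')$, and let $X''_\C$ be its complex Zariski closure, which has dimension $d$.

The points at infinity and the secant directions of $X''_\C$ lie in an algebraic subset of $\mathbb P^{m+N-1}(\C)$ of dimension $\leq2d<m$. For a small generic rational matrix $A$, the projectivized kernel of $\pi_A(x',x''):=x'-Ax''$ misses this subset. So $\pi_A$ is finite and injective on $X''_\C$. In particular, it maps Zariski closed subsets of $X''_\C$ to Zariski closed sets. It commutes with conjugation, so only real points of $X''_\C$ have real images. Therefore, $\pi_A$ maps $X''$ homeomorphically onto an algebraic set, and maps its algebraic subsets onto algebraic sets.

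By Lemma \ref{overQ}, the map $h:=P\circ h'-Ah'$ has all the required properties. It is close to $\psi$ on $X_0$.\qed

\section{Applications}\label{s:app}

\subsection{Analytic germs}
The next result answers the real case of the local version of Question A, also posed in \cite{Pa}. For algebraic germs with an isolated singularity, a $\Q$-algebraic model was found in \cite[Thm.1.14]{GS}.

\begin{cor}
Every real analytic set germ of dimension $d$ is homeomorphic to the germ at the origin of an algebraic subset of $\R^{2d+1}$ defined over $\Q$.
\end{cor}
\begin{proof}
By Mostowski's theorem \cite{Mo}, see also \cite{BPR}, the germ is homeomorphic to the germ at a point $p$ of a real algebraic set. Replacing that set by the Zariski closure of a small neighborhood of $p$ in it, we may assume that it has dimension $d$. Apply Theorem \ref{main} with $X_1:=\{p\}$, and translate the rational point $h(p)$ to the origin.
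\end{proof}

\subsection{Arbitrary real closed fields and subfields}

\begin{cor}
Let $R$ be a real closed field. Every algebraic set $X\subset R^n$ of dimension $d$ is semialgebraically homeomorphic to an algebraic subset of $R^{2d+1}$ defined over $\Q$, and hence over every subfield of $R$.
\end{cor}
\begin{proof}
Let $R_0$ be the field of real algebraic numbers. Apply Hardt's theorem over $R_0$ \cite[Thm.9.3.2]{BCR} to the family of all zero sets of polynomials of a given degree. It shows that $X$ is semialgebraically homeomorphic to the extension $(X_0)_R$ of an algebraic set $X_0\subset R_0^n$.

By Theorem \ref{main}, $(X_0)_\R$ is semialgebraically homeomorphic to an algebraic subset of $\R^{2d+1}$ whose real ideal is generated by rational polynomials $f_1,\dots,f_s$. The existence of a homeomorphism of a given complexity between these two sets is a first-order statement over $R_0$, so it holds over $R$. The family $\{f_1,\dots,f_s\}$ is reliable by \cite[\S3.4]{FG}. This means that it generates the ideal of its zero set over every real closed field.
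\end{proof}

\subsection{Smooth manifolds}
The Nash--Tognoli theorem over the rationals of \cite{GS} gives models that are $\Q$-nonsingular and $\Q$-algebraic. Models defined over $\Q$ were announced in \cite{BT}, but the proof given there is incomplete, see \cite[\S1.2]{FG}. They follow from Section \ref{s:tools} alone, by keeping track of one rational point.

\begin{thm}
Let $M$ be a compact smooth manifold of dimension $d$. Every smooth embedding $M\to\R^{2d+1}$ can be approximated by smooth embeddings whose images are nonsingular algebraic sets defined over $\Q$.
\end{thm}
\begin{proof}
Embed each connected component of $M$ in some $\R^N$ so that it coincides with $\R^d\times\{0\}$ near the origin. It is bordant to a $\Q$-manifold by \cite{Mi}. Apply Proposition \ref{tognoli} with $Z$ a point and $L:=\{0\}$. We obtain a diffeomorphic $\Q$-manifold with a rational point. By Lemma \ref{overQ}, we may thus assume that $M$ is a $\Q$-manifold defined over $\Q$.

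Approximate the given embedding by a polynomial map $P$ over $\Q$. Apply the generic projection theorem \cite[Cor.6.3.5]{FG} to the graph of $P|_M$. For a small generic rational matrix $A$, the map $v\mapsto P(v)-Av$ is a $\Q$-biregular isomorphism from $M$ onto a $\Q$-manifold in $\R^{2d+1}$. This image is defined over $\Q$ by Lemma \ref{overQ}.
\end{proof}

\end{document}
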